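# The v-Representability of Regular Densities in Three Dimensions via Difference-of-Moreau-Envelopes Smoothing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kohn–Sham density functional theory assumes that one electron density is a ground-state density both with and without the Coulomb interaction. We prove this in $\mathbb R^3$, for any number of electrons and for mixed states, under explicit conditions on the density. It suffices that $\rho$ is positive and that $\nabla\rho/\rho$ and $\Delta\rho/\rho$ are bounded, and nuclear cusps are also allowed. In particular, the densities that are representable by bounded potentials at every coupling constant are dense among all densities of finite kinetic energy. The proof writes the Hartree-exchange-correlation energy as a difference of two convex functionals and replaces each by its Moreau envelope. We bound the gradients of the envelopes uniformly in the smoothing parameter. The gradient of their difference then converges to the exact Hartree-exchange-correlation potential.

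## 1. Introduction

We study $N\ge2$ electrons in $\mathbb R^3$ with Hamiltonian

$$H_\lambda(v)=\sum_{i=1}^N\big(-\Delta_{x_i}+v(x_i)\big)+\lambda W,\qquad W=\sum_{i<j}\frac1{|x_i-x_j|},\tag{1}$$

where $\lambda\ge0$ is the coupling constant. Given $\rho\ge0$ with $\int\rho=N$, the *$v$-representability problem* is to

$$\text{find } v\in L^{3/2}+L^\infty \text{ such that }\rho\text{ is the density of a mixed ground state of }H_\lambda(v).\tag{2}$$

Hohenberg and Kohn (1964) addressed uniqueness in (2) and assumed existence. The method of Kohn and Sham (1965) needs solutions $v^1$ at $\lambda=1$ and $v^0$ at $\lambda=0$ for the same $\rho$. Their difference $v^0-v^1$ is the Hartree-exchange-correlation potential.

Lieb (1983) proved that, for each fixed $\lambda$, problem (2) is solvable for a dense set of densities. His argument does not identify these densities, and two dense sets need not meet. To our knowledge, the following questions have remained open; see the surveys by Lewin et al. (2023) and Penz et al. (2023b).

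- **Q1.** Do explicit regularity conditions on $\rho$ guarantee that (2) has a solution?
- **Q2.** Are the densities for which (2) is solvable at both $\lambda=0$ and $\lambda=1$ dense?

We answer both questions affirmatively. Let $L_\lambda(\rho)$ be the least kinetic plus interaction energy of a mixed state with density $\rho$. This functional is convex, and the solutions of (2) are its negative subgradients. Hence

$$E_{\rm Hxc}=L_1-L_0\tag{3}$$

is a difference-of-convex (DC) functional, and the Kohn–Sham construction asks for a point at which both components are subdifferentiable.

Our tool is the difference-of-Moreau-envelopes (DME) smoothing studied by Sun and Sun (2021), in which each convex component is replaced by its own Moreau envelope. The gradient of each envelope is a potential $v_\mu$, up to sign, that exactly represents a nearby proximal density $\rho_\mu$. In a metric weighted by $\rho$, these are related by

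$$\rho_\mu=\rho\,(1+\mu v_\mu).\tag{4}$$

We use (4) twice. It yields a maximum principle for $v_\mu$, and it gives a favorable sign to the highest-order term in the differentiated Schrödinger equation. Together these keep $v_\mu$ bounded as $\mu\downarrow0$.

### 1.1. Contributions

1. We bound the gradients of both envelopes in the uniformly local $L^2$ norm, independently of $\mu$ (Theorem 1).
2. We solve (2) for every $\lambda\ge0$ and every density satisfying Assumption 1 below (Theorem 2). The potential lies in $L^2+L^\infty$, and it is bounded if $\Delta\rho/\rho$ is bounded. This answers Q1.
3. We show that the DME gradient converges to the exact Hartree-exchange-correlation potential, and that the densities representable at all couplings are dense (Theorem 3). This answers Q2.

**Table 1. Existence results for problem (2) and its variants**

| Setting | Densities | Potentials | Reference |
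|---|---|---|---|
| Lattice | Interior occupations | Lattice functions | Chayes et al. (1985) |
| Coarse-grained | Positive cell averages | Constant on cells | Lammert (2006) |
| One-dimensional torus | Positive, in $H^1$ | Distributions in $H^{-1}$ | Sutter et al. (2024) |
| $\mathbb R^3$ | An unspecified dense set depending on $\lambda$ | $L^{3/2}+L^\infty$ | Lieb (1983) |
| $\mathbb R^3$ | An explicit dense set independent of $\lambda$ | $L^2+L^\infty$ or $L^\infty$ | Theorems 2 and 3 |

### 1.2. Notations and Organization

We write $B_r(z)$ for a ball in $\mathbb R^3$ and set $\|v\|_{\rm ul}=\sup_z\|v\|_{L^2(B_1(z))}$. A point of $\mathbb R^{3N}$ is $(x,Y)$ with $x=x_1$. The gradient in $x$ is $\nabla_1=(\partial_1,\partial_2,\partial_3)$. Functions on $\mathbb R^3$ multiply functions on $\mathbb R^{3N}$ through the variable $x$.

Wave functions take values in $\ell^2$, and $\langle\cdot,\cdot\rangle$ is the real part of its inner product. We put

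$$[\Xi](x)=\Big(N\int|\Xi(x,Y)|^2dY\Big)^{1/2},\qquad(\Xi,\Xi')=N\int\langle\Xi,\Xi'\rangle,\qquad\|\Xi\|^2=(\Xi,\Xi).$$

Constants $C,C_0,C_1,\dots$ may depend on $N$, $\lambda$ and $\rho$, but not on $\mu\in(0,1]$ or on the center $z$ of a ball.

Section 2 discusses earlier work. Section 3 sets up the smoothing, Section 4 proves the uniform bound, and Section 5 passes to the limit. Section 6 states what remains open. Standard facts (P1)–(P5) and the proofs of the auxiliary results are in the Electronic Companion.

## 2. Related Work

### 2.1. Representability of Densities

The convex formulation of (2) is due to Lieb (1983). Englisch and Englisch (1983) exhibited densities of finite kinetic energy that are not representable, so some further hypothesis is necessary.

Positive results are available when the domain of the functional has relative interior points, because convex analysis then supplies a subgradient. This is the case on lattices (Chayes et al. 1985), after coarse-graining (Lammert 2006), and in one dimension with distributional potentials (Sutter et al. 2024, Corso 2025). In $\mathbb R^3$ the domain has empty relative interior in $L^1\cap L^3$, and this argument fails. Garrigue (2022) studied approximate representability in the continuum. Our account of the literature on (2) covers work up to 2025.

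### 2.2. Moreau Envelopes of DC Functions and Density Functionals

Smoothing the two components of a DC function separately goes back to Hiriart-Urruty (1991). Themelis et al. (2020) and Sun and Sun (2021) based algorithms on it. Stochastic and higher-order versions appear in Hu et al. (2024) and Kabgani et al. (2026).

Kvaal et al. (2014) introduced Moreau envelopes into density functional theory and built a regularized Kohn–Sham theory from the envelopes of $L_1$ and $L_0$. Penz et al. (2023a) identified the inversion method of Zhao et al. (1994) with this regularization. They obtained convergence as $\mu\downarrow0$ for densities assumed to be representable. Our contribution is the estimate that removes this assumption.

### 2.3. A Priori Estimates for Ground States

Prescribing the density forces $x\mapsto\Psi(x,\cdot)/\sqrt{\rho(x)}$ to take values in a sphere, and the Moreau envelope is a Ginzburg–Landau relaxation of this constraint. Our approach was suggested by the regularity theory of stable harmonic maps (Schoen and Uhlenbeck 1984) and its use in eigenvalue optimization (Karpukhin and Stern 2024).

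The Cauchy–Schwarz step in Theorem 1 is a localized form of the zero-temperature Bogoliubov inequality (see Wagner 1966). Lemma 2 uses the Schrödinger inequality of Hoffmann-Ostenhof and Hoffmann-Ostenhof (1977). Lemma 5 integrates local bounds over the other electrons, as in Hoffmann-Ostenhof et al. (2001).

## 3. Smooth Approximation of the Hartree-Exchange-Correlation Energy

### 3.1. Assumptions and Representability

A *mixed state* is a sequence $\Psi=(\Psi_n)$ of antisymmetric wave functions with spin such that $\sum_n\int|\Psi_n|^2=1$. Collecting $n$ and the spins into one index, we regard $\Psi$ as a map $\mathbb R^{3N}\to\ell^2$. Its density is $[\Psi]^2$, and

$$L_\lambda(\sigma)=\inf\Big\{\int|\nabla\Psi|^2+\lambda W|\Psi|^2\ :\ \Psi\text{ a mixed state},\ [\Psi]^2=\sigma\Big\}.$$

By (P1), the infimum is finite and attained on $\mathcal I_N=\{\sigma\ge0:\int\sigma=N,\ \sqrt\sigma\in H^1\}$. We call a minimizer an *optimal state* for $\sigma$.

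**Definition 1.** A mixed state is a *ground state* of $H_\lambda(v)$ if each nonzero $\Psi_n$ is an eigenfunction at the bottom of the antisymmetric spectrum. Its density is then *represented by $v$ at coupling $\lambda$*.

**Assumption 1.** We have $\rho=a^2$ and $\int\rho=N$, where $a\in H^2_{\rm loc}(\mathbb R^3)$ is positive. With $b=\Delta a/a$, there is $K\ge1$ such that

1. $|\nabla a|\le Ka$;
2. $b\le K$ everywhere, and $|b|\le K$ outside a compact set.

Under Assumption 1 we have $a\in H^2$, $\|b\|_{\rm ul}<\infty$, and

$$a(x')\le e^{K|x-x'|}a(x),\qquad \tfrac12\Delta\rho=\rho\,\big(b+|\nabla a|^2/a^2\big).\tag{5}$$

Summing over unit cubes and using (5) gives, for every function $v$,

$$\int v^2\rho\le C\|v\|_{\rm ul}^2.\tag{6}$$

**Remark 1.**

1. The assumption holds whenever $\rho>0$ and both $\nabla\rho/\rho$ and $\Delta\rho/\rho$ are bounded.
2. It also holds for normalized finite sums $a=\sum_jc_je^{-\kappa_j|x-R_j|}$ with $c_j,\kappa_j>0$. These have nuclear cusps.
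3. For one particle, the potential must equal $b$ up to a constant. A condition on $b$ is therefore natural.

### 3.2. Properties of the Difference-of-Moreau-Envelopes Smoothing

We work with relative densities in the Hilbert space $\mathcal X=L^2(\mathbb R^3,\rho\,dx)$ and set $\phi_\lambda(g)=L_\lambda(\rho g)$. The target density corresponds to the constant function $\mathbf 1$. Since $g\mapsto\rho g$ is continuous from $\mathcal X$ to $L^1$, the function $\phi_\lambda$ is proper, convex and lower semicontinuous. Define

$$M_{\mu\phi_\lambda}(h)=\min_{g\in\mathcal X}\Big\{\phi_\lambda(g)+\frac1{2\mu}\|g-h\|_{\mathcal X}^2\Big\},\qquad F_\mu=M_{\mu\phi_1}-M_{\mu\phi_0}.$$

Let $g^\lambda_\mu$ be the minimizer for $h=\mathbf 1$, and call $v^\lambda_\mu=(g^\lambda_\mu-1)/\mu$ the *proximal potential*. By (P2), $F_\mu$ has a Lipschitz gradient and

$$\nabla F_\mu(\mathbf 1)=\mu^{-1}(g_\mu^0-g_\mu^1)=v_\mu^0-v_\mu^1.\tag{7}$$

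The two components are estimated in the same way, so we fix $\lambda\ge0$ and drop the superscript. Put $\rho_\mu=\rho g_\mu$, which gives (4). Let $\Psi$ be an optimal state for $\rho_\mu$, and set

$$E_\mu=L_\lambda(\rho_\mu)+\int v_\mu\rho_\mu,\qquad U=\sum_iv_\mu(x_i)+\lambda W,$$

$$\mathfrak q(\Xi,\Xi')=(\nabla\Xi,\nabla\Xi')+\big(\Xi,(U-E_\mu)\Xi'\big).$$

We consider $\mathfrak q$ on its full form domain, with no symmetry imposed.

**Proposition 1 (Proximal Potentials).** *Suppose Assumption 1 holds.*

1. *We have $v_\mu\ge-1/\mu$, $\int v_\mu\rho=0$, and $0\le E_\mu\le L_\lambda(\rho)$.*
2. *Whenever $\sigma/\rho\in\mathcal X$, we have $L_\lambda(\sigma)+\int v_\mu\sigma\ge E_\mu$.*
3. *The state $\Psi$ is a ground state of $H_\lambda(v_\mu)$, and $\mathfrak q(\Xi,\Psi)=0$ for every $\Xi$ in the form domain.*

*Proof.* See EC.2. ∎

## 4. Uniform Bounds on the Proximal Potentials

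Assumption 1 is in force throughout this section. We will perturb $\Psi$ in the coordinates of a single electron, which destroys antisymmetry. The first lemma shows that leaving the antisymmetric sector lowers the energy by at most a fixed amount.

**Lemma 1.** *There is $C_1$ such that*

$$\int|\nabla f|^2+v_\mu f^2\ge-C_1\int f^2\qquad\text{for all real }f\in C_c^\infty(\mathbb R^3).\tag{8}$$

*Set $C_0=NC_1+L_\lambda(\rho)$. Then $Q(\Xi,\Xi')=\mathfrak q(\Xi,\Xi')+C_0(\Xi,\Xi')$ is nonnegative on the full form domain. For $\Xi$ in this domain and almost every $x$,*

$$\int|\nabla_Y\Xi|^2+\big(U-v_\mu(x)-E_\mu\big)|\Xi|^2\,dY\ge-C_0\int|\Xi|^2dY.\tag{9}$$

*Proof.* See EC.3.1. ∎

Next, relation (4) gives a maximum principle.

**Lemma 2.** *We have $v_\mu\le C_0+K$ and $\rho_\mu\le C\rho$. Moreover, $v_\mu\in L^\infty\cap H^1_{\rm loc}$ and $\Psi\in H^2$.*

*Proof.* See EC.3.2. ∎

In particular, $m=\|v_\mu\|_{\rm ul}$ is finite for each $\mu$. We now estimate two perturbations of $\Psi$. The first is multiplication by a function of one electron.

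**Lemma 3.** *For every real $f\in C_c^\infty(B_3(z))$,*

$$\int|v_\mu|f^2\le C\|f\|_{H^1}^2,\qquad Q(f\Psi,f\Psi)+\|f\Psi\|^2+\|\nabla_1(f\Psi)\|^2\le C\rho(z)\|f\|_{H^1}^2.$$

*Proof.* See EC.3.3. ∎

The second is a local translation of one electron. Let $\eta\in C_c^\infty(B_2(z))$ be a translate of a fixed cutoff, with $\eta=1$ on $B_1(z)$. Put $p=v_\mu+\mu v_\mu^2/2=v_\mu(1+g_\mu)/2$. By (4) and Lemma 2,

$$\tfrac12|v_\mu|\le|p|\le C|v_\mu|,\qquad\rho\nabla p=\rho_\mu\nabla v_\mu.\tag{10}$$

**Lemma 4.** *If $\Xi\in H^1$ has bounded support in $x$, then*

$$\mathfrak q(\Xi,\partial_k\Psi)=-\big(\Xi,(\partial_kv_\mu+\lambda\,\partial_kW)\Psi\big),\qquad k=1,2,3.\tag{11}$$

*Furthermore,*

$$\sum_{k=1}^3Q(\eta\,\partial_k\Psi,\eta\,\partial_k\Psi)\le C\rho(z)(1+m).\tag{12}$$

*Proof.* See EC.3.4. ∎

By (11), the pairing of the two perturbations measures the force $\nabla v_\mu$. The right side of (12) is only linear in $m$, and this closes the estimate.

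**Theorem 1.** *Suppose Assumption 1 holds and $\lambda\ge0$. Then $\sup_{0<\mu\le1}\|v_\mu\|_{\rm ul}<\infty$.*

*Proof.* Fix $z$ and a real $f\in C_c^\infty(B_1(z))$. Since $\eta=1$ on $B_1(z)$, equations (10) and (11) give

$$Q(f\Psi,\eta\,\partial_k\Psi)=-\int f\rho\,\partial_kp-\lambda\big(f\Psi,(\partial_kW)\Psi\big)+C_0(f\Psi,\partial_k\Psi).\tag{13}$$

Because $Q$ is nonnegative, the Cauchy–Schwarz inequality, Lemma 3 and (12) yield

$$|Q(f\Psi,\eta\,\partial_k\Psi)|\le C\rho(z)(1+m)^{1/2}\|f\|_{H^1}.$$

We have $|\partial_kW|\le\sum_{j\ge2}|x-x_j|^{-2}$. By Hardy's inequality and Lemma 3, the last two terms of (13) are bounded in absolute value by

$$C\big(\|\nabla_1(f\Psi)\|+\|f\Psi\|\big)\,\|\nabla_1(\eta\Psi)\|\le C\rho(z)\|f\|_{H^1}.$$

Therefore

$$\Big|\int f\rho\,\partial_kp\Big|\le C\rho(z)(1+m)^{1/2}\|f\|_{H^1}.$$

This extends to all $f\in H^1_0(B_1(z))$, since $p\in H^1_{\rm loc}$. By Assumption 1, multiplication by $\rho(z)/\rho$ is bounded on that space uniformly in $z$. Hence

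$$\|\nabla p\|_{H^{-1}(B_1(z))}\le C(1+m)^{1/2}.$$

Lemma 3 with $f=\eta$, together with (10), gives $\|p\|_{L^1(B_1(z))}\le C$. By Nečas' inequality (P5) and (10),

$$\|v_\mu\|_{L^2(B_1(z))}\le2\|p\|_{L^2(B_1(z))}\le C(1+m)^{1/2}.$$

Taking the supremum over $z$ gives $m\le C(1+m)^{1/2}$. Since $m$ is finite, it is bounded independently of $\mu$. ∎

## 5. Exact Potentials

Theorem 1 will produce a representing potential with $\|v\|_{\rm ul}<\infty$. The next lemma places such a potential in the class required by (2).

**Lemma 5.** *Suppose Assumption 1 holds, $\|v\|_{\rm ul}<\infty$, and $v$ represents $\rho$ at coupling $\lambda$. For every $K'$ there is $C'$, independent of $z$, with the following property: if $|b|\le K'$ on $B_4(z)$, then $|v|\le C'$ on $B_1(z)$.*

*Proof.* See EC.4. ∎

**Theorem 2.** *Suppose Assumption 1 holds and $\lambda\ge0$. As $\mu\downarrow0$, the proximal potentials $v^\lambda_\mu$ converge in $\mathcal X$ to a potential $v^\lambda\in L^2+L^\infty$ that represents $\rho$ at coupling $\lambda$. If $b$ is bounded, then $v^\lambda\in L^\infty$.*

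*Proof.* By Theorem 1 and (6), the gradients $\nabla M_{\mu\phi_\lambda}(\mathbf 1)=-v_\mu$ are bounded in $\mathcal X$. By (P2), $v_\mu$ converges in $\mathcal X$ to some $v$ with $-v\in\partial\phi_\lambda(\mathbf 1)$. The limit satisfies $\|v\|_{\rm ul}<\infty$ and $\int v\rho=0$. The subgradient inequality therefore reads

$$L_\lambda(\sigma)+\int v\sigma\ge L_\lambda(\rho)\qquad\text{whenever }\sigma/\rho\in\mathcal X.\tag{14}$$

Apply (14) to the density of a normalized antisymmetric function in $C_c^\infty$. These functions form a form core by (P3). Thus $H_\lambda(v)\ge L_\lambda(\rho)$ on the antisymmetric sector.

An optimal state for $\rho$ has energy $L_\lambda(\rho)+\int v\rho=L_\lambda(\rho)$. Each of its nonzero components therefore attains the lower bound, and it is a ground state.

Finally, $b$ is bounded outside a compact set, so Lemma 5 shows that $v$ is bounded outside a larger compact set. As $v\in L^2_{\rm loc}$, we get $v\in L^2+L^\infty\subset L^{3/2}+L^\infty$. If $b$ is bounded, Lemma 5 applies to every $z$. ∎

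In particular, every interacting ground-state density that satisfies Assumption 1 has an exact Kohn–Sham potential, namely $v^0$. We now combine the two components.

**Theorem 3.**

1. *Under Assumption 1, we have $v^0-v^1\in\partial\phi_1(\mathbf 1)-\partial\phi_0(\mathbf 1)$, and*
$$|F_\mu(\mathbf 1)-E_{\rm Hxc}(\rho)|\le C\mu,\qquad\nabla F_\mu(\mathbf 1)\to v^0-v^1\ \text{ in }\mathcal X\text{ as }\mu\downarrow0.$$
2. *For every $\sigma\in\mathcal I_N$ there are densities $\rho_n$ with $\sqrt{\rho_n}\to\sqrt\sigma$ in $H^1$, each of which is represented by a bounded potential at every coupling $\lambda\ge0$.*

*Proof.* The inclusion and the convergence in part 1 follow from (7) and the proof of Theorem 2. Inserting the subgradient inequality into the definition of the envelope gives

$$L_\lambda(\rho)-\frac\mu2\|v^\lambda\|_{\mathcal X}^2\le M_{\mu\phi_\lambda}(\mathbf 1)\le L_\lambda(\rho).$$

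Subtracting these bounds for $\lambda=1$ and $\lambda=0$ proves the estimate.

For part 2, choose nonnegative $\chi_n\in C_c^\infty$ converging to $\sqrt\sigma$ in $H^1$. Set

$$a_n=c_n\big(\chi_n+n^{-1}e^{-\sqrt{1+|x|^2}}\big),$$

where $c_n$ is chosen so that $\int a_n^2=N$. Then $c_n\to1$ and $a_n\to\sqrt\sigma$ in $H^1$. For each $n$, the functions $\nabla a_n/a_n$ and $\Delta a_n/a_n$ are bounded. Theorem 2 applies to $\rho_n=a_n^2$. ∎

## 6. Concluding Remarks

We have shown that smoothing $L_1$ and $L_0$ separately yields exact potentials in the limit, for an explicit dense class of densities in $\mathbb R^3$. The proof needs no spectral gap, no nondegeneracy of the ground state, and no smallness of the interaction.

Assumption 1 is a sufficient condition, and we do not characterize all representable densities. Nor do we prove that every molecular ground-state density satisfies it. That would require lower bounds on such densities, including at infinity, which may fail. Our ground states are mixed, and our potentials are bounded at infinity but are not shown to have a limit there. A rate for the convergence of $v_\mu$ is also open.

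# Electronic Companion

## EC.1. Preliminaries

We use the following published results.

**(P1)** (Lieb 1983, Sections 1 and 4.) The functional $L_\lambda$ is convex and lower semicontinuous on $L^1$, and its domain is $\mathcal I_N$. For $\sigma\in\mathcal I_N$ the infimum defining it is attained, and
$$0\le L_\lambda(\sigma)\le C_{N,\lambda}\Big(1+\int|\nabla\sqrt\sigma|^2\Big).$$

**(P2)** (Brezis 1973, Propositions 2.6 and 2.11.) Let $\phi$ be proper, convex and lower semicontinuous on a Hilbert space, and let $g$ be its proximal point at $h$. Then $\nabla M_{\mu\phi}(h)=(h-g)/\mu\in\partial\phi(g)$, and $\nabla M_{\mu\phi}$ is $1/\mu$-Lipschitz. If $\nabla M_{\mu\phi}(h)$ stays bounded as $\mu\downarrow0$, it converges in norm to an element of $\partial\phi(h)$.

**(P3)** If $U\in L^1_{\rm loc}$ is bounded below, then $C_c^\infty$ is dense in the form domain $\{\Xi\in H^1:\int U_+|\Xi|^2<\infty\}$ of $-\Delta+U$ (Simon 1979). If $\|v\|_{\rm ul}<\infty$, then $H_\lambda(v)$ is self-adjoint on $H^2$ with form domain $H^1$ (Reed and Simon 1978, Theorem XIII.96, and the Kato–Rellich theorem). In both cases, antisymmetrizing $C_c^\infty$ gives a form core for the antisymmetric sector.

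**(P4)** (Simon 1982, Theorem C.1.2.) If $U$ is in the Kato class of $\mathbb R^{3N}$ and $(-\Delta+U)u=Eu$, then
$$|u(X)|^2\le C\int_{|X'-X|\le1}|u(X')|^2dX',$$
with $C$ independent of $X$ and $u$. The total potential of (1) is in the Kato class when $\|v\|_{\rm ul}<\infty$.

**(P5)** (Nečas' inequality; Boyer and Fabrie 2013, Section IV.1.) On a unit ball $B$,
$$\|p\|_{L^2(B)}\le C\big(\|\nabla p\|_{H^{-1}(B)}+\|p\|_{L^1(B)}\big)\qquad\text{for all }p\in L^2(B).$$

We also use Hardy's inequality $\||x-x_j|^{-1}\Xi\|\le2\|\nabla_1\Xi\|$ for $j\ge2$, and the bound $|\nabla[\Xi]|\le[\nabla_1\Xi]$. For a real smooth $f(x)$ with compact support, expanding the gradients gives

$$\mathfrak q(f\Xi,f\Xi)=\mathfrak q(f^2\Xi,\Xi)+\int|\nabla f|^2[\Xi]^2.\tag{EC.1}$$

## EC.2. Proofs in Section 3

*Proof of Proposition 1.* Since $L_\lambda(\rho_\mu)$ is finite, we have $g_\mu\ge0$ and $\int\rho_\mu=N$. Hence $v_\mu\ge-1/\mu$ and $\int v_\mu\rho=0$.

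By (P2), $-v_\mu\in\partial\phi_\lambda(g_\mu)$, which is part 2. Taking $\sigma=\rho$ gives $E_\mu\le L_\lambda(\rho)$. By (4), $E_\mu=L_\lambda(\rho_\mu)+\mu\int v_\mu^2\rho\ge0$. This proves part 1.

The density of an antisymmetric function in $C_c^\infty$ is bounded and compactly supported. Part 2 thus shows that $\mathfrak q\ge0$ on such functions. The potential $U$ is locally integrable and bounded below, so (P3) extends this to all antisymmetric functions in the form domain.

The state $\Psi$ lies in that domain and satisfies $\mathfrak q(\Psi,\Psi)=0$. Each nonzero $\Psi_n$ is therefore a minimizer, and hence an eigenfunction with eigenvalue $E_\mu$. The Hamiltonian commutes with antisymmetrization, so the weak eigenvalue equation holds against test functions of any symmetry. ∎

## EC.3. Proofs in Section 4

### EC.3.1. Proof of Lemma 1

Fix an $N$-dimensional space $S$ of real functions in $C_c^\infty(\mathbb R^3)$. Choose $t>0$ such that $t\chi^2\le\rho/2$ for every $L^2$-normalized $\chi\in S$. For such $\chi$, let

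$$\sigma=(1+t/N)\rho-t\chi^2.$$

Then $\int\sigma=N$, $\sigma\ge\rho/2$, and $\sigma/\rho$ is bounded. Also $\int|\nabla\sqrt\sigma|^2\le\frac12\int|\nabla\sigma|^2/\rho\le C$, so $L_\lambda(\sigma)\le C$ by (P1). Proposition 1 gives $L_\lambda(\sigma)-t\int v_\mu\chi^2\ge0$. Thus

$$\int v_\mu\chi^2\le C\qquad\text{for all normalized }\chi\in S.$$

Now let $f\in C_c^\infty$ be real and normalized. Choose orthonormal $\chi_2,\dots,\chi_N\in S$ that are orthogonal to $f$. Form the Slater determinant of $f,\chi_2,\dots,\chi_N$ with all spins equal.

Its Coulomb energy is at most the sum of the direct terms, since the exchange integrals are nonnegative. Every direct term contains some $\chi_j$, and $\|\chi_j^2*|\cdot|^{-1}\|_\infty\le C$. Hence its total energy is at most $\int(|\nabla f|^2+v_\mu f^2)+C$. This energy is at least $E_\mu\ge0$, which proves (8).

By (P3), inequality (8) extends to the form domain of $-\Delta+v_\mu$. Apply it componentwise in each of the variables $x_2,\dots,x_N$, and use $W\ge0$ and $E_\mu\le L_\lambda(\rho)$. This gives (9). Applying it in all $N$ variables gives $Q\ge0$. ∎

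### EC.3.2. Proof of Lemma 2

Let $\psi=[\Psi]=\sqrt{\rho_\mu}\in H^1$, and put

$$A=\sqrt{1+\mu(C_0+K)},\qquad\zeta=1-\frac{Aa}{\max\{\psi,Aa\}},\qquad\varphi=\zeta\psi=(\psi-Aa)_+.$$

Then $0\le\zeta\le1$ and $\psi|\nabla\zeta|\le A|\nabla a|+|\nabla\psi|\in L^2$. Hence $\zeta\Psi$ is in the form domain. By Proposition 1, inequality (9), and $[\nabla_1\Psi]\ge|\nabla\psi|$,

$$
\begin{aligned}
0=\mathfrak q(\zeta\Psi,\Psi)&\ge\int\zeta|\nabla\psi|^2+\psi\nabla\zeta\cdot\nabla\psi+(v_\mu-C_0)\zeta\psi^2\\
&=\int\nabla\varphi\cdot\nabla\psi+(v_\mu-C_0)\psi\varphi.
\end{aligned}
$$

Since $b\le K$, and $Aa<\psi$ wherever $\varphi>0$,

$$\int\nabla\varphi\cdot\nabla\psi=\int|\nabla\varphi|^2-A\int ba\varphi\ge-K\int\psi\varphi.$$

It follows that $\int(v_\mu-C_0-K)\psi\varphi\le0$. By (4), the set $\{\varphi>0\}$ is exactly $\{v_\mu>C_0+K\}$. This set must therefore be null. So $v_\mu\le C_0+K$, and (4) gives $\rho_\mu\le C\rho$.

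Together with $v_\mu\ge-1/\mu$, this shows that $v_\mu$ is bounded. Since $\psi\in H^1\cap L^\infty$, we have $v_\mu=(\psi^2/a^2-1)/\mu\in H^1_{\rm loc}$. Finally, $\Delta\Psi=(U-E_\mu)\Psi\in L^2$ by Hardy's inequality, so $\Psi\in H^2$. ∎

### EC.3.3. Proof of Lemma 3

Write $|v_\mu|=2(v_\mu)_+-v_\mu$. The first estimate then follows from Lemma 2 and (8).

On $B_3(z)$ we have $\rho_\mu\le C\rho(z)$, by Lemma 2 and (5). Identity (EC.1) and Proposition 1 give

$$\mathfrak q(f\Psi,f\Psi)=\int|\nabla f|^2\rho_\mu.$$

This bounds $Q(f\Psi,f\Psi)+\|f\Psi\|^2$ as claimed. By (9),

$$\|\nabla_1(f\Psi)\|^2\le\mathfrak q(f\Psi,f\Psi)+\int(C_0+|v_\mu|)f^2\rho_\mu\le C\rho(z)\|f\|_{H^1}^2.\qquad∎$$

### EC.3.4. Proof of Lemma 4

Differentiate $-\Delta\Psi+(U-E_\mu)\Psi=0$ in the sense of distributions. The product rule applies because $\Psi\in H^2$, $v_\mu\in L^\infty\cap H^1_{\rm loc}$, and $W\in W^{1,1}_{\rm loc}$, and because all the products are locally integrable by Hardy's inequality. This proves (11) for $\Xi\in C_c^\infty$.

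Both sides of (11) are continuous in $\Xi\in H^1$ when the support in $x$ stays in a fixed ball. For the term with $\partial_kv_\mu$, this follows from $\int_{B}|\nabla v_\mu|^2\rho_\mu<\infty$ on every ball $B$. For the term with $\partial_kW$, it follows from Hardy's inequality. Thus (11) holds as stated.

Apply (EC.1) to $\partial_k\Psi$, and apply (11) with $\Xi=\eta^2\partial_k\Psi$. Summing over $k$ gives

$$\sum_kQ(\eta\,\partial_k\Psi,\eta\,\partial_k\Psi)=T_1+T_2+T_3,$$

where

$$
\begin{aligned}
T_1&=\int(|\nabla\eta|^2+C_0\eta^2)[\nabla_1\Psi]^2,\\
T_2&=-\frac12\int\eta^2\,\nabla v_\mu\cdot\nabla\rho_\mu,\\
T_3&=-\frac{\lambda N}2\int\eta^2\,\nabla_1W\cdot\nabla_1|\Psi|^2.
\end{aligned}
$$

Let $\tilde\eta\in C_c^\infty(B_3(z))$ be a translate of a fixed cutoff, with $\tilde\eta=1$ on $B_2(z)$.

*The kinetic term.* Lemma 3 gives $T_1\le C\|\nabla_1(\tilde\eta\Psi)\|^2\le C\rho(z)$.

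*The external term.* By (4), $\nabla\rho_\mu=g_\mu\nabla\rho+\mu\rho\nabla v_\mu$. Since $\nabla p=g_\mu\nabla v_\mu$,

$$T_2=-\frac12\int\eta^2\nabla p\cdot\nabla\rho-\frac\mu2\int\eta^2\rho|\nabla v_\mu|^2\le\frac12\int p\,\operatorname{div}(\eta^2\nabla\rho).$$

By (5), $|\operatorname{div}(\eta^2\nabla\rho)|\le C\rho(z)(1+|b|)$, and this function is supported in $B_2(z)$. The Cauchy–Schwarz inequality, (10), and $\|b\|_{\rm ul}<\infty$ give $T_2\le C\rho(z)m$.

*The interaction term.* Write

$$T_3=-\frac{\lambda N}2\int\nabla_1W\cdot\nabla_1(\eta^2|\Psi|^2)+\lambda N\int\eta\,\nabla\eta\cdot\nabla_1W\,|\Psi|^2.$$

Both integrals converge absolutely by Hardy's inequality. For almost every $Y$, the function $\omega=\eta^2|\Psi(\cdot,Y)|^2$ is nonnegative, compactly supported, and in $H^2(\mathbb R^3)$. Hence

$$\int\nabla_1W\cdot\nabla\omega\,dx=4\pi\sum_{j\ge2}\omega(x_j)\ge0,$$

so the first part of $T_3$ is nonpositive. By Hardy's inequality and Lemma 3, the second part is at most $C\|\nabla_1(\tilde\eta\Psi)\|^2\le C\rho(z)$.

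Adding the three bounds proves (12). ∎

## EC.4. Proofs in Section 5

*Proof of Lemma 5.* Here $\Psi$ denotes a ground state of $H_\lambda(v)$ with $[\Psi]=a$ and eigenvalue $E$. Constants may also depend on $v$. Put

$$U'=\sum_{j\ge2}v(x_j)+\lambda W,\qquad(If)(x)=\int\frac{e^{-|x-x'|}}{|x-x'|^2}f(x')\,dx'.$$

By (6) and Hardy's inequality, $\Delta\Psi=(v+U'-E)\Psi\in L^2$. Thus $\Psi\in H^2$.

*The other electrons.* Every term of $U'$ depends on at least one variable in $Y$, and both $v$ and $|\cdot|^{-1}$ are uniformly locally square integrable. Therefore

$$\sup_{x,Y'}\int_{|Y-Y'|\le1}|U'(x,Y)|^2dY\le C.$$

Apply (P4) to each component of $\Psi$ and sum. Multiply by $|U'|^2$ and integrate over $Y$. By Fubini's theorem and (5),

$$[U'\Psi]^2(x)\le C\int_{B_1(x)}\rho\le C\rho(x).\tag{EC.2}$$

*The gradient.* Let $\kappa=2K+2$ and $G=(\kappa^2-\Delta)\Psi$. By (EC.2), $[G]\le C(1+|v|)a$. Moreover,

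$$\nabla\Psi=\int_0^\infty e^{-\kappa^2t}\,\nabla e^{t\Delta}G\,dt.$$

On $L^2(dY)$, the operator $e^{t\Delta_Y}$ is a contraction and $\nabla_Ye^{t\Delta_Y}$ has norm at most $t^{-1/2}$. The explicit heat kernel in $x$ and Minkowski's inequality then give

$$[\nabla e^{t\Delta}G](x)\le Ct^{-2}\int e^{-|x-x'|^2/(8t)}[G](x')\,dx'.$$

For $r>0$, the inequality $\kappa^2t+r^2/(16t)\ge\kappa r/2$ implies

$$\int_0^\infty t^{-2}e^{-\kappa^2t-r^2/(8t)}dt\le16\,r^{-2}e^{-\kappa r/2}.$$

Since $\kappa/2-K=1$, we conclude from (5) that

$$[\nabla\Psi]\le Ca\,(1+I|v|).\tag{EC.3}$$

*The potential.* Differentiate $\rho=[\Psi]^2$ twice, use the eigenvalue equation, and integrate by parts in $Y$. This gives, almost everywhere,

$$\tfrac12\Delta\rho=[\nabla\Psi]^2+v\rho+N\int(U'-E)|\Psi|^2dY.$$

Divide by $\rho$ and use (5), (EC.2) and (EC.3). We obtain

$$|v-b|\le C(1+I|v|)^2.\tag{EC.4}$$

*Improving integrability.* Suppose $|b|\le K'$ on $B_4(z)$. For $r\in\{2,3,4\}$, the contribution to $I|v|$ on $B_{r-1}(z)$ from points outside $B_r(z)$ is at most $C\|v\|_{\rm ul}$. We treat the remaining contribution in three steps, with bounds independent of $z$.

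1. Since $v\in L^2(B_4(z))$, the Hardy–Littlewood–Sobolev inequality gives $I|v|\in L^6(B_3(z))$. By (EC.4), $v\in L^3(B_3(z))$.
2. The kernel of $I$ lies in $L^{24/19}$, so Young's inequality gives $I|v|\in L^8(B_2(z))$. By (EC.4), $v\in L^4(B_2(z))$.
3. The kernel also lies in $L^{4/3}$, so Hölder's inequality gives $I|v|\in L^\infty(B_1(z))$. By (EC.4), $v$ is bounded on $B_1(z)$.

This proves the lemma. ∎
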